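\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[On endpoint $L^2$ maximal estimates]
{On endpoint $L^2$ maximal estimates for hyperbolic Schr\"odinger equations and
general dispersive symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification.} 42B25, 35Q41}
\thanks{{\em Key words and phrases.} maximal estimate, hyperbolic Schr\"odinger
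equation, compensated integrability}

\begin{abstract}
We prove that the global maximal inequality of Cowling and Carbery holds at its
endpoint: for every real symbol $\phi$ of order $m>1$, the operator
$f\mapsto\sup_{|t|\le1}|e^{it\phi(D)}f|$ maps $H^{m/2}$ into $L^2$, on $\R^n$ as
well as on $\T^n$. For symbols of principal type we also prove the local strong
type estimate in $H^{(n+1-\alpha)/2}$ with respect to $\alpha$-dimensional
measures. As a consequence, the global $L^2$ maximal estimate for the hyperbolic
Schr\"odinger equation holds in $H^s$ if and only if $s\ge1$, in every dimension
and signature. The dyadic frequencies are summed in absolute value, by means of a
monotone determinant functional and Serre's inequality for positive tensors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

This note is concerned with the endpoint case of two classical $L^2$ estimates for
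the maximal function of a dispersive flow.

Let $n\ge2$, and let $\phi$ be a real, measurable, locally bounded function on
$\R^n$ which is smooth for large $|\xi|$ and satisfies there
\begin{equation}\label{symbol}
|\partial^\beta\phi(\xi)|\le C_\beta|\xi|^{m-|\beta|}\qquad\text{for all }\beta.
\end{equation}
The first estimate, which goes back to Cowling \cite{Co} and Carbery \cite{Ca}, is
\begin{equation}\label{global}
\Big\|\sup_{|t|\le1}|e^{it\phi(D)}f|\Big\|_{L^2(\R^n)}\le C\|f\|_{H^s}.
\end{equation}
It holds for $s>m/2$, and so does its analogue on $\T^n$. For the second, let
$0<\alpha\le n$, and call a Borel measure $\sigma$ on $\R^n$
\emph{$\alpha$-dimensional} if $\sigma(B(x,r))\le r^\alpha$ for all $x$ and all
$r\le1$. If $\phi$ is of \emph{principal type}, i.e.,
$|\nabla\phi(\xi)|\ge c|\xi|^{m-1}$ for large $|\xi|$, then local smoothing gives
\begin{equation}\label{local}
\Big\|\sup_{|t|\le1}|e^{it\phi(D)}f|\Big\|_{L^2(\sigma)}\le C\|f\|_{H^s}
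\end{equation}
for $s>(n+1-\alpha)/2$ and all $\alpha$-dimensional $\sigma$ on the unit ball. For
Lebesgue measure this is due to Sj\"olin \cite{Sj} and Vega \cite{Ve} (see
\cite{BD}, \cite{KPV} for general symbols). For $\alpha<n$ we refer to \cite{SS},
\cite{BBCR}, \cite{EP}.

For $\phi(\xi)=|\xi|^2$ these exponents are not optimal. The local problem for
Lebesgue measure was solved up to the endpoint in \cite{Bo}, \cite{DGL},
\cite{DZ}, and convergence at the endpoint has recently been obtained in the plane
\cite{OAI} and on tori \cite{LWW}. For the hyperbolic Schrödinger equation, on the
other hand, they cannot be lowered. Rogers, Vargas and Vega \cite{RVV} showed that
$s\ge1/2$ is then necessary in \eqref{local} for Lebesgue measure, and they
reached $s=1/2$ when $n=2$. For $n\ge3$ the endpoint was left open, and we know of
no published endpoint result in these dimensions for either \eqref{global} or
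\eqref{local}.

At a single dyadic frequency both endpoint estimates are easy. The difficulty is
to sum the frequencies, since $H^{1/2}(\R)\not\subset L^\infty(\R)$. For $m=1$ this
cannot be done: \eqref{global} fails at $s=1/2$ for $\phi(\xi)=\xi_1$, and also for
$\phi(\xi)=|\xi|$ (Walther \cite{Wa}). We shall see that for $m>1$ it can always
be done, even without any cancellation between different frequencies.

Let $f=\sum_{k\ge0}f_k$ be a Littlewood--Paley decomposition, with $\widehat{f_k}$
supported in $2^{k-1}\le|\xi|\le2^{k+1}$ for $k\ge1$, and put
$$
\mathcal Sf(x):=\sup_{|t|\le1}\ \sum_{k\ge0}\big|e^{it\phi(D)}f_k(x)\big|.
$$
This function dominates the maximal function above. Our main result reads as
follows.

\begin{theorem}\label{main}
Assume that $\phi$ satisfies \eqref{symbol} with $m>1$.
\begin{itemize}
\item[(a)] On $\R^n$, and also on $\T^n$, we have
$\|\mathcal Sf\|_{L^2}\le C\|f\|_{H^{m/2}}$.
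\item[(b)] If $\phi$ is of principal type, then
$\|\mathcal Sf\|_{L^2(\sigma)}\le C\|f\|_{H^{(n+1-\alpha)/2}}$ for every
$\alpha$-dimensional measure $\sigma$ on the unit ball, with $C$ independent of
$\sigma$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{hyp}
Let $\phi(\xi)=\xi_1^2+\dots+\xi_p^2-\xi_{p+1}^2-\dots-\xi_n^2$, and assume that
$d:=\min\{p,n-p\}\ge1$.
\begin{itemize}
\item[(i)] Estimate \eqref{global} holds if and only if $s\ge1$.
\item[(ii)] Let $n-d+1\le\alpha\le n$. Then \eqref{local} holds uniformly for all
$\alpha$-dimensional measures on the unit ball if and only if $s\ge(n+1-\alpha)/2$.
\item[(iii)] If $d\ge2$, the analogue of \eqref{global} on $\T^n$ holds if and only
if $s\ge1$.
\end{itemize}
\end{corollary}

By applying Theorem \ref{main} to the high frequency tails of $f$, we see that the
series $\sum_ke^{it\phi(D)}f_k(x)$ converges uniformly in $|t|\le1$ for almost
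every $x$. In case (b), Frostman's lemma then shows that for
$f\in H^{(n+1-\alpha)/2}$ the solution is continuous in $t$ for all $x$ outside a
set of $\alpha$-dimensional Hausdorff \emph{measure} zero.

The proof uses two results from the literature, which we state in
Section \ref{estimates}: Serre's inequality \cite{Se}, and Yomdin's quantitative
Sard theorem \cite{Yo}. The latter is not needed for quadratic $\phi$. Two further
ideas are borrowed. That the lines through a typical point of a thin set lie close
to a proper subspace is familiar from multilinear Kakeya theory \cite{Gu} and from
the decomposability bundle of Alberti and Marchese \cite{AM}. Multilinear Kakeya
estimates also play a role in the endpoint theorem of \cite{LWW}. Counting new
directions by the growth of $\log\det$ is a standard device in regression theory
(see, e.g., \cite{LW}).

\medskip
\noindent\textsc{Convention:}
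We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$.
Constants may depend on $n,m,\alpha$ and the bounds for the symbols. Inequalities
between real symmetric matrices are meant in the sense of quadratic forms. Points
of $\R^{n+1}$ are written $z=(x,t)$. The divergence of an $n\times n$ matrix field
is taken row by row, in $x$ only.

\section{Reduction to functions with spectrum near a hypersurface}\label{reduction}

\subsection{An embedding theorem}
All parts of Theorem \ref{main} follow from one statement. Let $\phi_k$, $k\ge0$,
be real smooth functions on $\R^n$ which are supported in a fixed ball and bounded
in every $C^N$, uniformly in $k$. No relation between them is assumed.

\begin{theorem}\label{embedding}
Let $m>1$, let $\sigma$ be an $\alpha$-dimensional measure on $\R^n$, and let
$U_k\in L^2(\R^{n+1})$, $k\ge0$, satisfy
\begin{equation}\label{support}
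\supp\widehat{U_k}\subset\big\{(\xi,\tau):|\xi|\le C_02^k,\
|2^{-km}\tau-\phi_k(2^{-k}\xi)|\le C_02^{-k}\big\}
\end{equation}
with a fixed constant $C_0$. Then
$$
\int\sup_{t\in\R}\Big(\sum_k|U_k(x,t)|\Big)^2d\sigma(x)
\lesssim\sum_k2^{k(m+n-\alpha)}\|U_k\|_2^2 .
$$
\end{theorem}

\noindent{\bf Reduction of Theorem \ref{main} to Theorem \ref{embedding}.}
Choose a real $\beta\in C_c^\infty(\R^n\setminus\{0\})$ which equals $1$ for
$1/4\le|\xi|\le4$. Put $\phi_k(\xi):=2^{-km}\phi(2^k\xi)\beta(\xi)$ for large $k$,
and $\phi_k:=0$ for the remaining $k$. Let $\chi(x)$ and $\psi(t)$ be Schwartz
functions with compactly supported Fourier transforms, of modulus at least $1$ on
$[-\pi,\pi]^n$ and $[-1,1]$, respectively.

For (a) on $\R^n$ we take $U_k:=\psi(t)e^{it\phi(D)}f_k$. For (a) on $\T^n$, and
for (b), we take $U_k:=\chi(x)\psi(t)e^{it\phi(D)}f_k$. In each case
$|\tau-\phi(\xi)|\lesssim2^{k(m-1)}$ on the support of $\widehat{U_k}$, so that
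\eqref{support} holds. Moreover $\|U_k\|_2\lesssim\|f_k\|_2$, and (a) follows by
taking for $\sigma$ a multiple of Lebesgue measure.

In case (b), $\widehat{U_k}$ is obtained from $\widehat{f_k}(\eta)$ by integration
against a constant multiple of $\hat\chi(\xi-\eta)\hat\psi(\tau-\phi(\eta))$. This
kernel has $L^1$-norm $O(1)$ in $(\xi,\tau)$. Its $L^1$-norm over $|\eta|\sim2^k$ is
$O(2^{-k(m-1)})$, since for large $k$ some fixed directional derivative of $\phi$
has size $2^{k(m-1)}$ on the ball $|\eta-\xi|\lesssim1$. By Schur's test,
$\|U_k\|_2^2\lesssim2^{-k(m-1)}\|f_k\|_2^2$, and (b) follows. \qed

\subsection{The necessary conditions in Corollary \ref{hyp}}
The sufficiency is contained in Theorem \ref{main}. The necessity follows from
examples of the kind used in \cite{RVV} and \cite{EP}. In suitable orthogonal
coordinates, $\phi=2\eta\cdot\zeta\pm|\omega|^2$ with $\eta,\zeta\in\R^d$. Let
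$x=(y,y',y'')$ be the dual coordinates, let $N$ be large and $c>0$ small.

(i) Let $\hat f$ be the indicator function of the box on which $|\eta_1|\le N$,
$|\zeta_1-N|\le1/N$, and all other coordinates have modulus at most $1$. Suppose
that $|y_1|,|y_1'|\le cN$ and that the other coordinates of $x$ have modulus at
most $c$. At time $t=-y_1/(2N)$ we then have
$x\cdot\xi+t\phi(\xi)=Ny_1'+O(c)$ on the box. Thus the left-hand side of
\eqref{global} is $\gtrsim N$, whereas $\|f\|_{H^s}\sim N^s$.

(ii) Take instead the set $|\eta|\le N$, $|\zeta-Ne_1|\le1$, $|\omega|\le1$. With
the same choice of $t$, the maximal function is $\gtrsim N^d$ on
$$
X:=\{x:|x|\le c,\ |y_a|\le c/N\text{ for }2\le a\le d\}.
$$
Since $\alpha\ge n-d+1$, a small multiple of $N^{n-\alpha}1_X\,dx$ is
$\alpha$-dimensional. Hence \eqref{local} implies
$N^{2d}N^{n-\alpha-d+1}\lesssim N^{2s+d}$, i.e., $2s\ge n+1-\alpha$.

(iii) Order the coordinates so that $\phi=\xi_1^2-\xi_2^2+\xi_3^2-\xi_4^2+\cdots$.
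Let $f$ be the sum of the characters with frequencies $(a+N,a,b+1,b,0,\dots,0)$,
where $0\le a,b\le N/10$ and $a,b,N$ are integers. Then
$$
|e^{it\phi(D)}f(x)|=\Big|\sum_ae^{ia(x_1+x_2+2Nt)}\Big|\,
\Big|\sum_be^{ib(x_3+x_4+2t)}\Big| .
$$
If $|x_3+x_4|\le1$, there is a $t\in[-1,1]$ with $x_1+x_2+2Nt\in2\pi\Z$ and
$|x_3+x_4+2t|\le\pi/N$. So the maximal function is $\gtrsim N^2$ on a fixed set of
positive measure, whereas $\|f\|_{H^s}\sim N^{s+1}$. \qed

\section{Velocity tensors and sparse sets}\label{sparse}

From now on we prove Theorem \ref{embedding}. By monotone convergence we may assume
that only the frequencies $0\le k\le k_0$ occur; no constant will depend on $k_0$.
We put
$$
c_k:=2^{k(m+n-\alpha)},\qquad a_k^2:=c_k\|U_k\|_2^2,
$$
and normalize so that $\sum a_k^2=1$. By linearization and duality it suffices to
show that
\begin{equation}\label{goal}
\sum_j\int|U_j(x,t(x))|\,g(x)\,d\sigma(x)\lesssim1
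\end{equation}
for every Borel function $t(x)$ and every $g\ge0$ with $\|g\|_{L^2(\sigma)}=1$. We
fix $t(\cdot)$ and $g$, and denote by $\mu_0$ the image of $g^2d\sigma$ under the map
$x\mapsto(x,t(x))$.

\subsection{Why few frequencies can peak at the same time: an informal discussion}
This subsection only serves as motivation. The function $U_j$ varies on the scale
$2^{-j}$ in space and $2^{-jm}$ in time. Since $m>1$, waves of much higher frequency
travel much faster. On the time scale of $U_j$ their energy is therefore spread
along \emph{spatial} lines. If the directions of these lines span a subspace $E$ at
most points of some region, the energy there is spread along planes parallel to $E$.

Suppose now that the velocities of $U_j$ lie in $E$ as well. Then the mean of
$|U_j|^2$ over such planes changes slowly in time. So $U_j$ can only saturate the
maximal estimate on a set which is sparse in these planes, and such a set carries
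little of the energy of the higher frequencies. Thus each frequency which
contributes fully to \eqref{goal} at a given point should enlarge $E$, and this can
happen at most $n$ times. Below, a determinant takes the place of $\dim E$.

\subsection{The tensors and a monotone functional}
For $l\in\Z$, an \emph{$l$-cell} is a box of the standard half-open grid in
$\R^{n+1}$ with side lengths $2^{-l}$ in $x$ and $2^{-lm}$ in $t$. We use the Cauchy
kernels
$$
p_l(x,t):=\frac1\pi\frac{2^{-lm}}{2^{-2lm}+t^2}\prod_{a=1}^n
\frac1\pi\frac{2^{-l}}{2^{-2l}+x_a^2},\qquad P_l\nu:=p_l*\nu .
$$
They have the following elementary properties. Here $\nu$ is a finite positive
measure; in (P1) it may also take values in the positive semidefinite matrices.
\begin{itemize}
\item[(P1)] $P_l\nu(z)\sim P_l\nu(w)$ whenever $z,w$ lie in a fixed dilate of an
$l$-cell.
\item[(P2)] $|\nabla_xP_l\nu|\lesssim2^lP_l\nu$.
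\item[(P3)] If $l'<l$, then $p_l\le2^{(l-l')(n+m)}p_{l'}$, and $p_{l'}=\rho*p_l$ for a
probability density $\rho\sim p_{l'}$.
\end{itemize}
If $\widehat W$ is supported in $|\xi|\lesssim2^j$, $|\tau|\lesssim2^{jm}$, then a
reproducing formula gives
\begin{equation}\label{bernstein}
|W|^2\lesssim P_j|W|^2,\qquad
\int\sup_tP_j|W|^2(x,t)\,dx\lesssim2^{jm}\|W\|_2^2 .
\end{equation}
If $H\ge0$ has comparable values at any two points of $\R^n$ at distance
$\lesssim2^{-j}$, where $j\ge0$, then
\begin{equation}\label{frostman}
\int H\,d\sigma\lesssim2^{j(n-\alpha)}\int H\,dx .
\end{equation}
In particular, we have the single frequency estimate
\begin{equation}\label{single}
\int\sup_t|U_j(x,t)|^2\,d\sigma(x)\lesssim a_j^2 .
\end{equation}

Let $v_k(\xi):=(\nabla\phi_k)(2^{-k}\xi)$ be the normalized group velocity. We define
$$
V_k:=v_k(D_x)U_k,\qquad A_k:=c_k\operatorname{Re}(V_k\otimes\overline{V_k}),\qquad
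\mu:=\mu_0+\sum_k\tr A_k\,dz .
$$
The matrices $A_k(z)$ are positive semidefinite, and the total mass of $\mu$
satisfies $1\le|\mu|\lesssim1$. Put $\gamma:=\min\{1,m-1\}$. The next lemma says
that $A_k$ is almost divergence free on coarser scales. This is where we need
$m>1$.

\begin{lemma}\label{divergence}
For $l\le k$ we have
$$
2^{-l}\|\dv P_lA_k\|_{L^1(\R^{n+1})}\lesssim\big(2^{-\gamma(k-l)}+2^{-l}\big)a_k^2 .
$$
\end{lemma}

\begin{proof}
Put $U(x,t):=U_k(2^{-k}x,2^{-km}t)$ and $V:=(\nabla\phi_k)(D_x)U$. As a bilinear
expression in $U$ and $\overline U$, the vector $\dv(V\otimes\overline V)$ has the
symbol $i\nabla\phi_k(\xi)\,[\nabla\phi_k(\xi')\cdot(\xi-\xi')]$. By Taylor's formula,
\begin{align*}
\nabla\phi_k(\xi')\cdot(\xi-\xi')={}&(\tau-\tau')-(\tau-\phi_k(\xi))+(\tau'-\phi_k(\xi'))\\
&+\sum_{a,b}r_{ab}(\xi,\xi')(\xi-\xi')_a(\xi-\xi')_b ,
\end{align*}
with functions $r_{ab}$ which are smooth uniformly in $k$. Hence
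$$
\dv(V\otimes\overline V)=\partial_th_0+h_1+\sum_{a,b}\partial_a\partial_bh_{ab},
$$
where $\|h_0\|_1+\|h_{ab}\|_1\lesssim\|U\|_2^2$ and, by \eqref{support},
$\|h_1\|_1\lesssim2^{-k}\|U\|_2^2$. For $h_0$ and $h_1$ these bounds follow from
Cauchy--Schwarz and Plancherel. For $h_{ab}$ we first cut the symbol off smoothly
outside $|\xi|,|\xi'|\le C_0$. Fourier inversion then writes $h_{ab}$ as a
superposition, with an integrable weight, of products of translates of $U$ and
$\overline U$.

We let the derivatives fall on the kernel and obtain
$$
\|\dv P_{l-k}(V\otimes\overline V)\|_1\lesssim
\big(2^{(l-k)m}+2^{-k}+2^{2(l-k)}\big)\|U\|_2^2 .
$$
In the original coordinates the divergence acquires the factor $2^k$, and the
lemma follows.
\end{proof}

Our construction will be carried out at a sequence of accuracies. Fix an integer
$\Lambda\ge64(n+m)/\gamma$, and put
$$
L_r:=\Lambda^rL_0,\qquad\de_r:=2^{-\gamma L_r/2}\qquad(r\ge0).
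$$
The positive integer $L_0$ will be chosen in Section \ref{iteration}. Until then,
all constants are independent of $L_0$ and $r$. We fix $r\ge1$ and write $L=L_r$,
$\de=\de_r$. To each frequency $j\ge2L$ we attach a fine and a coarse level,
$$
i:=j-L_{r-1},\qquad i':=j-L .
$$
Then $i\ge L$, $i'<i$, and
\begin{equation}\label{parameters}
2^{(j-i)(n+m)}\le\de^{-1/32},\qquad 2^{-i}\de^{-1}\le2^{-i'},\qquad
2^{-L}\le2^{-\gamma L}=\de^2 .
\end{equation}
For $l\in\Z$ we define
$$
T_l:=\de^2(P_l\mu)I+\sum_{k\ge l+L}P_lA_k,\qquad G_l:=\frac{T_l}{P_l\mu},\qquad
\Phi_l:=\int(\log\det G_l)\,P_l\mu\,dz .
$$
By the definition of $\mu$ we have $\de^2I\le G_l\le2I$, so that
$|\Phi_l|\lesssim L$. By (P1), $G_l(z)\sim G_l(w)$ on every fixed dilate of an
$l$-cell. Finally, for a small constant $c_0>0$, let
$$
Z_j:=\{z:\ \text{the inequality }G_i(z)\ge c_0G_{i'}(z)\text{ fails}\},\qquad
\Delta_j:=\Phi_{i'}-\Phi_i .
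$$

\begin{lemma}\label{monotone}
If $c_0$ is sufficiently small, then
\begin{equation}\label{increment}
\int_{Z_j}P_i\mu+\int\tr\big(G_{i'}^{-1}P_{i'}A_j\big)\lesssim\Delta_j .
\end{equation}
Moreover, $\sum_{j\ge2L}\Delta_j\lesssim L^2$.
\end{lemma}

\begin{proof}
Write $p_{i'}=\rho*p_i$ as in (P3). Since $i'+L=j<i+L$, we have
\begin{equation}\label{tower}
T_{i'}=\rho*T_i+B,\qquad B:=\sum_{j\le k<i+L}P_{i'}A_k\ge P_{i'}A_j .
\end{equation}
For positive definite matrices let
$$
\mathcal D(G,G'):=\tr(G'^{-1}G)-n-\log\det(G'^{-1}G).
$$
This is the sum of the non-negative numbers $\kappa-1-\log\kappa$ over the
eigenvalues $\kappa$ of $G'^{-1}G$. Since
$\int\tr(G_{i'}^{-1}T_{i'})=n|\mu|$, it follows from \eqref{tower} that
$$
\iint\rho(z-w)\,\mathcal D\big(G_i(w),G_{i'}(z)\big)P_i\mu(w)\,dw\,dz
=\Delta_j-\int\tr(G_{i'}^{-1}B).
$$
Let $w\in Z_j$, and let $z$ lie in the same $i'$-cell as $w$. Then
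$G_{i'}(z)^{-1}G_i(w)$ has an eigenvalue which is at most $Cc_0\le1/2$, so that
$\mathcal D\gtrsim1$. The integral of $\rho(z-w)$ over these $z$ is $\gtrsim1$. This
proves \eqref{increment}.

The sum of the $\Delta_j=\Phi_{j-L}-\Phi_{j-L_{r-1}}$ over any interval of integers
telescopes to at most $2L$ terms of size $O(L)$, which gives the second claim.
\end{proof}

\subsection{Precise definition of the sparse sets}
Let $j\ge2L$, and let $Q$ be an $i'$-cell with center $z_Q$. Put
$G_Q:=G_{i'}(z_Q)$. Let $E_Q\subset\R^n$ be the span of the eigenvectors of $G_Q$
with eigenvalue at least $\de$, and let $\Pi_Q$ be the orthogonal projection onto
$E_Q^\perp$. Thus
\begin{equation}\label{projection}
\Pi_Q\le\de\,G_Q^{-1}.
\end{equation}
With $\lambda:=2^{-i}\de^{-1/2}$, we denote by $M_Qh(x,t)$ the mean value of
$h(x+y,t)$ over the disc $\{y\in E_Q:|y|\le\lambda\}$. If $E_Q=\{0\}$, then $M_Q$ is
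the identity.

Fix a Schwartz function on $\R^{n+1}$ which has compactly supported Fourier
transform and modulus at least $1$ on the unit cube. Let $\chi_Q$ be its translate
and dilate adapted to $Q$, and put
$$
W_Q:=\chi_QU_j,\qquad h_Q:=P_i|W_Q|^2 .
$$

\begin{definition}\label{defsparse}
For $j\ge2L_r$, the \emph{sparse set} of frequency $j$ at stage $r$ is
$$
S_{j,r}:=\bigcup_Q\big\{z\in Q:\ h_Q(z)>\de^{-1/32}M_Qh_Q(z)\big\},
$$
where $Q$ runs through all $i'$-cells. For $j<2L_r$ we put $S_{j,r}:=\R^{n+1}$.
\end{definition}

\section{The two basic estimates}\label{estimates}

\subsection{A gain off the sparse sets}
We shall use the following case of Yomdin's theorem \cite{Yo}. \emph{If $\psi$ is a
real $C^N$ function on a ball in $\R^e$ and $0<\eps\le1$, then the set
$\{\psi(\zeta):|\nabla\psi(\zeta)|\le\eps\}$ can be covered by $C\eps^{-e/N}$
intervals of length $\eps$, where $C$ depends only on $e$, $N$, the radius of the
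ball and a bound for $\|\psi\|_{C^N}$.} For a quadratic polynomial this is
elementary, since the set where $|\nabla\psi|\le\eps$ is then convex.

\begin{lemma}\label{slow}
Let $E\subset\R^n$ be a subspace, $\Pi$ the orthogonal projection onto $E^\perp$,
and $0<\eps\le1$. Let $M$ denote the mean over a centered disc in $E$ of radius
$R\ge1/\eps$. If $W\in L^2(\R^{n+1})$, and if
$$
|\xi|\lesssim1,\qquad|\tau-\phi_j(\xi)|\lesssim\eps,\qquad
|\Pi\nabla\phi_j(\xi)|\lesssim\eps
$$
on the support of $\widehat W$, then
$$
\int\sup_tM|W|^2(x,t)\,dx\lesssim\eps^{1/2}\|W\|_2^2 .
$$
\end{lemma}

\begin{proof}
Write $x=(y,y')$ and $\xi=(\eta,\zeta)$ according to $\R^n=E\oplus E^\perp$. Let
$\chi$ be a Schwartz function on $E$ with compactly supported Fourier transform and
$|\chi|\ge1$ on the unit ball. For fixed $(y_0,y')$, consider
$$
w(y,t):=\chi\big((y-y_0)/R\big)\,W(y,y',t).
$$
The cut-off moves the frequency $\eta$ by $O(\eps)$. So if
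$(\eta,\tau)\in\supp\hat w$, there is a $\zeta$ with
$$
|\zeta|\lesssim1,\qquad|\tau-\phi_j(\eta,\zeta)|\lesssim\eps,\qquad
|\nabla_\zeta\phi_j(\eta,\zeta)|\lesssim\eps .
$$
For fixed $\eta$, Yomdin's theorem with $N=2n$ shows that these $\tau$ form a set of
measure $O(\eps^{1/2})$. (If $E=\R^n$, this is obvious.) By Cauchy--Schwarz in $\tau$
and Plancherel's theorem,
$$
\sup_tM|W|^2(y_0,y',t)\lesssim R^{-\dim E}\sup_t\|w(\cdot,t)\|_{L^2(E)}^2
\lesssim\eps^{1/2}R^{-\dim E}\|w\|_{L^2(E\times\R)}^2 .
$$
It remains to integrate in $(y_0,y')$.
\end{proof}

\begin{proposition}\label{off}
For every $r\ge1$,
$$
\sum_j\int_{\{x:\,(x,t(x))\notin S_{j,r}\}}|U_j(x,t(x))|^2\,d\sigma(x)
\lesssim\de_r^{1/16}L_r^2 .
$$
\end{proposition}

\begin{proof}
Denote the $j$-th integral by $I_j$. It vanishes unless $j\ge2L$. For
$z\in Q\setminus S_{j,r}$, it follows from \eqref{bernstein}, (P3),
\eqref{parameters} and Definition \ref{defsparse} that
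$$
|U_j(z)|^2\le|W_Q(z)|^2\lesssim\de^{-1/32}h_Q(z)\le\de^{-1/16}P_iM_Q|W_Q|^2(z).
$$
By (P1) we may apply \eqref{frostman} to the supremum in $t$ of the right-hand side.
Since $P_i$ is an average of translations, we find that
\begin{equation}\label{Ij}
I_j\lesssim\de^{-1/16}\,2^{j(n-\alpha)}\sum_Q\int\sup_tM_Q|W_Q|^2\,dx .
\end{equation}

Split $W_Q=W_Q'+W_Q''$, where $W_Q'$ is the Fourier projection of $W_Q$ to the set
$|\Pi_Qv_j(\xi)|\le\de^{1/4}$. On the Fourier support of $W_Q$ we have
$|2^{-jm}\tau-\phi_j(2^{-j}\xi)|\lesssim2^{-L}$, and moreover
$2^j\lambda\ge\de^{-1/2}$. Hence Lemma \ref{slow} applies to
$W_Q'(2^{-j}x,2^{-jm}t)$ with $\eps=\de^{1/4}$. For $W_Q''$ we use \eqref{bernstein}
and Plancherel's theorem. This yields
\begin{equation}\label{split}
\int\sup_tM_Q|W_Q|^2\,dx\lesssim2^{jm}\Big(\de^{1/8}\|W_Q\|_2^2
+\de^{-1/2}\|\Pi_Qv_j(D_x)W_Q\|_2^2\Big).
\end{equation}

Clearly $\sum_Q\|W_Q\|_2^2\lesssim\|U_j\|_2^2$. In the last term we write
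$$
v_j(D_x)W_Q=\chi_QV_j+[v_j(D_x),\chi_Q]U_j .
$$
The kernel $K$ of $v_j(D_x)$ satisfies $\int|y||K(y)|\,dy\lesssim2^{-j}$, and
$\sum_Q|\chi_Q(x-y,t)-\chi_Q(x,t)|^2\lesssim2^{2i'}|y|^2$. So, by Minkowski's
inequality,
$$
c_j\sum_Q\big\|[v_j(D_x),\chi_Q]U_j\big\|_2^2\lesssim2^{-2L}a_j^2\le\de^4a_j^2 .
$$
Next, $|\chi_Q(z)|^2\lesssim|Q|\,p_{i'}(z_Q-z)$. By \eqref{projection} and (P1),
\begin{align*}
c_j\|\chi_Q\Pi_QV_j\|_2^2=\int|\chi_Q|^2\tr(\Pi_QA_j)
&\lesssim\de\,|Q|\tr\big(G_Q^{-1}P_{i'}A_j(z_Q)\big)\\
&\lesssim\de\int_Q\tr\big(G_{i'}^{-1}P_{i'}A_j\big).
\end{align*}
By \eqref{increment}, the sum of these terms over $Q$ is $O(\de\Delta_j)$. Inserting
all this into \eqref{split} and \eqref{Ij} gives
$I_j\lesssim\de^{1/16}(a_j^2+\Delta_j)$. We conclude by Lemma \ref{monotone}.
\end{proof}

\subsection{The measure of the sparse sets}
Serre's inequality \cite{Se} states that \emph{for every smooth, compactly supported
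field $T$ of positive semidefinite symmetric $n\times n$ matrices on $\R^n$,}
\begin{equation}\label{serre}
\big\|(\det T)^{1/n}\big\|_{L^{n/(n-1)}(\R^n)}\le C_n\|\dv T\|_{L^1(\R^n)} .
\end{equation}
We use it to compare the measure of two neighborhoods of a sparse set. For
$F\subset\R^{n+1}$ and $r\ge0$, put
$$
N_{j,r}(F):=\sum_{Q\cap F\ne\emptyset}\int_QP_{j-L_r}\mu ,
$$
where $Q$ runs through the $(j-L_r)$-cells. If $w$ lies in an $l$-cell $Q$, then
$\int_Qp_l(z-w)\,dz\gtrsim1$. Hence, for Borel sets $F$,
\begin{equation}\label{neighborhood}
\mu(F)\lesssim N_{j,r}(F)\le|\mu| .
\end{equation}

\begin{proposition}\label{on}
There is a constant $C_1$ such that for all $r\ge1$ and all sets
$F_j\subset S_{j,r}$, $0\le j\le k_0$,
$$
\sum_jN_{j,r-1}(F_j)\le C_1L_r^2+C_1\de_r^{1/(32n)}\sum_jN_{j,r}(F_j).
$$
\end{proposition}

\begin{proof}
The terms with $j<2L$ contribute at most $2L|\mu|$ to the left-hand side. Let
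$j\ge2L$. For an $i'$-cell $Q$ and a small constant $c>0$, put
$$
\widetilde S_Q:=\big\{z\in3Q:\ h_Q(z)>c\,\de^{-1/32}M_Qh_Q(z)\big\}.
$$
Both $h_Q$ and $M_Qh_Q$ satisfy (P1) at level $i$. Therefore an $i$-cell which meets
$F_j\cap Q$ is contained in $\widetilde S_Q$, and
\begin{equation}\label{cover}
N_{j,r-1}(F_j)\le\int_{Z_j}P_i\mu
+\sum_{Q\cap F_j\ne\emptyset}\int_{\widetilde S_Q\setminus Z_j}P_i\mu .
\end{equation}

Fix $Q$ and a time $t$, and regard all sets as sliced at this time. Choose
orthonormal coordinates in which $G:=G_Q$ is diagonal, and tile $\R^n$ by boxes
$$
\Omega=x_0+2^{-i}\de^{-1}G^{1/2}\big[-\tfrac12,\tfrac12\big)^n .
$$
Their sides parallel to $E_Q$ have length at least $\lambda$. By
\eqref{parameters}, their diameter is $O(2^{-i'})$.

\smallskip
\noindent{\bf Step 1: the density of $\widetilde S_Q$ in $\Omega$.}
Let $D$ be a cube of diameter $\lambda$ in a plane $x+E_Q$. At each point of $D$ we
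have $M_Qh_Q\gtrsim|D|^{-1}\int_Dh_Q$. By Chebyshev's inequality, $\widetilde S_Q$
has relative measure $O(\de^{1/32})$ in $D$. Each slice of $\Omega$ parallel to $E_Q$
can be covered by such cubes of comparable total measure. Thus
\begin{equation}\label{density}
|\widetilde S_Q\cap\Omega|\lesssim\de^{1/32}|\Omega| .
\end{equation}
This also holds if $E_Q=\{0\}$, since then $\widetilde S_Q$ is empty unless
$\de^{1/32}>c$.

\smallskip
\noindent{\bf Step 2: rescaling the tensor.}
Write $x=x_0+2^{-i}\de^{-1}G^{1/2}y$ and
$\widetilde T(y):=G^{-1/2}T_i(x,t)G^{-1/2}$. Then
$$
\dv_y\widetilde T=2^{-i}\de^{-1}G^{-1/2}\dv_xT_i .
$$
Since $\|G^{-1/2}\|\le\de^{-1}$, the definition of $T_i$ and (P2) give
\begin{equation}\label{divT}
|\dv_y\widetilde T|\lesssim P_i\mu+e_j,\qquad
e_j:=2^{-i}\de^{-2}\Big|\dv\sum_{k\ge i+L}P_iA_k\Big| .
\end{equation}
On $3Q\setminus Z_j$ we have $G_i\ge c_0G_{i'}\gtrsim G$, and hence
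$(\det\widetilde T)^{1/n}\gtrsim P_i\mu$.

\smallskip
\noindent{\bf Step 3: application of Serre's inequality.}
Let $\theta\ge0$ be a fixed smooth function which equals $1$ on
$[-\frac12,\frac12]^n$ and is supported in $[-1,1]^n$. We apply H\"older's
inequality in $y$, then \eqref{density}, and then \eqref{serre} for
$\theta\widetilde T$. Since
$|\widetilde T\nabla\theta|\lesssim\tr\widetilde T=\tr(G^{-1}T_i)$, we obtain, after
returning to the variable $x$,
$$
\int_{(\widetilde S_Q\setminus Z_j)\cap\Omega}P_i\mu\,dx\lesssim
\de^{1/(32n)}\int_{2\Omega}\big(\tr(G^{-1}T_i)+P_i\mu+e_j\big)\,dx .
$$
We sum over the boxes $\Omega$ which meet $3Q$ and integrate in $t$. The integral on
the right then extends over a subset of a fixed dilate $CQ$, with bounded
multiplicity. On $CQ$, the kernel in \eqref{tower} satisfies
$\rho(z_Q-z)\gtrsim1/|Q|$. Moreover,
$\rho*T_i(z_Q)\le T_{i'}(z_Q)=P_{i'}\mu(z_Q)\,G$. It follows that
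$$
\int_{CQ}\big(\tr(G^{-1}T_i)+P_i\mu\big)\lesssim|Q|\,P_{i'}\mu(z_Q)
\lesssim\int_QP_{i'}\mu .
$$
The dilates $CQ$ have bounded overlap. So \eqref{cover} and \eqref{increment} imply
$$
N_{j,r-1}(F_j)\lesssim\Delta_j+\|e_j\|_1+\de^{1/(32n)}N_{j,r}(F_j).
$$

It remains to sum in $j$. By Lemma \ref{monotone}, $\sum\Delta_j\lesssim L^2$. By
Lemma \ref{divergence} and \eqref{parameters},
$$
\sum_{j\ge2L}\|e_j\|_1\lesssim\de^{-2}\sum_{i\ge L}\ \sum_{k\ge i+L}
\big(2^{-\gamma(k-i)}+2^{-i}\big)a_k^2
\lesssim\de^{-2}\big(2^{-\gamma L}+2^{-L}\big)\lesssim1 .
$$
This proves the proposition.
\end{proof}

\section{The iteration and the sum over frequencies: proof of Theorem
\ref{embedding}}\label{iteration}

Proposition \ref{on} alone does not bound the measure of the sparse sets, because
a larger neighborhood appears on its right-hand side. We therefore apply it to
points which are sparse at \emph{all} later stages, and iterate.

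We now fix $L_0$ so large that $C_1\de_r^{1/(32n)}\le\Lambda^{-3}$ for every
$r\ge1$, and define
$$
F_{j,0}:=\bigcap_{s\ge1}S_{j,s},\qquad
F_{j,r}:=\Big(\bigcap_{s>r}S_{j,s}\Big)\setminus S_{j,r}\quad(r\ge1).
$$
For fixed $j$ we have $S_{j,s}=\R^{n+1}$ when $s$ is large. Hence the Borel sets
$F_{j,r}$, $r\ge0$, form a partition of $\R^{n+1}$.

\begin{lemma}\label{packing}
For every $r\ge0$ we have $\sum_{j\le k_0}\mu(F_{j,r})\lesssim L_r^2$.
\end{lemma}

\begin{proof}
For $s\ge r$, let $b_s:=\sum_{j\le k_0}N_{j,s}(F_{j,r})$. By
\eqref{neighborhood}, this sequence is bounded by $(k_0+1)|\mu|$. For $s>r$ we have
$F_{j,r}\subset S_{j,s}$, so that Proposition \ref{on} gives
$$
b_{s-1}\le C_1L_s^2+\Lambda^{-3}b_s .
$$
We iterate this inequality. The remainder tends to zero since $(b_s)$ is bounded,
and $L_s=\Lambda^{s-r}L_r$. Thus
$$
b_r\le C_1\sum_{s>r}\Lambda^{-3(s-r-1)}L_s^2\lesssim L_r^2 ,
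$$
uniformly in $k_0$. The lemma now follows from \eqref{neighborhood}.
\end{proof}

Let $X_{j,r}:=\{x:(x,t(x))\in F_{j,r}\}$. Since $\mu_0\le\mu$, Lemma \ref{packing}
shows that
$$
\sum_j\int_{X_{j,r}}g^2\,d\sigma=\sum_j\mu_0(F_{j,r})\lesssim L_r^2 .
$$
On the other hand, by \eqref{single} and Proposition \ref{off},
$$
\sum_j\int_{X_{j,r}}|U_j(x,t(x))|^2\,d\sigma\lesssim
\begin{cases}1,&r=0,\\ \de_r^{1/16}L_r^2,&r\ge1.\end{cases}
$$
For each $r$ we apply the Cauchy--Schwarz inequality in $(j,x)$, and arrive at
$$
\sum_j\int|U_j(x,t(x))|\,g(x)\,d\sigma(x)
\lesssim L_0+\sum_{r\ge1}2^{-\gamma L_r/64}L_r^2\lesssim1 .
$$
This is \eqref{goal}. Theorem \ref{embedding} is proved, and with it
Theorem \ref{main} and Corollary \ref{hyp}. \qed

\end{document}
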